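\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathcal C}
\def\e{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Duality for the interior Bernoulli problem]
{A duality principle for the interior Bernoulli problem\\
and the Flucher--Rumpf conjecture in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all classical critical points of the Alt--Caffarelli functional with
constant boundary datum on an arbitrary bounded convex planar domain. As conjectured by
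Flucher and Rumpf in 1997, the associated interior Bernoulli problem has no solution
below a critical value of the parameter, exactly one at that value, and exactly two above
it. The solutions are not assumed to be connected, convex or stable. The proof transforms
the problem, with no loss of energy, into an obstacle problem for a quadratic form having
a single negative direction. We also show that, on a convex domain of any dimension, the
functional has at most one non-constant global minimizer, and that its z\!ero set is convex.
\end{abstract}

\maketitle

\centerline{\sc Plan of the paper}
\smallskip

1. Introduction

2. Setting of the primal problem

3. The duality principle

\hskip .5cm 3.1. The underlying idea

\hskip .5cm 3.2. The shape of solutions

\hskip .5cm 3.3. The dual problem

4. Counting the solutions

\hskip .5cm 4.1. Two comparison results

\hskip .5cm 4.2. Proof of Theorem \ref{t:main}

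5. Global minimizers in any dimension

6. Completion of the proofs

\section{Introduction}

In a convex variational problem every critical point is a global minimizer, and duality
supplies a certificate of this fact. Without convexity, one faces two further questions:
how many critical points there are, and which of them minimize the energy. A standard
test case is the problem of Alt and Caffarelli \cite{AC},
\begin{equation}\label{AC}
\inf\Big\{E_\lambda(u):=\int_\Omega|\nabla u|^2\,dx+\lambda^2\,|\{u>0\}|\ :\
u\in 1+H^1_0(\Omega)\Big\}.
\end{equation}
Apart from the constant $1$, its critical points are described by the \emph{interior
Bernoulli problem}: find a compact set $K\subset\Omega$ and a function $u$ such that
\begin{equation}\label{B}
\Delta u=0\ \text{ in }\Omega\setminus K,\qquad u=1\ \text{ on }\partial\Omega,\qquad
u=0\ \text{ on }K,\qquad|\nabla u|=\lambda\ \text{ on }\partial K .
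\end{equation}

Problem \eqref{AC}, with a different normalization of $\lambda$, is the motivating example
of the non-convex duality theory of Bouchitt\'e and Fragal\`a \cite{BF}. They identify
its value with that of a linear program in one more dimension, and use this to compute
global minimizers on a square. Their interpretation of the computations rests on the
expectation that there is one minimizer, or at most finitely many. Variants with linear
growth and with a supremal energy are studied in \cite{BP,CF}, and the threshold at which
the constant stops being optimal is studied in \cite{DK}.

When $\Omega$ is the unit disc, the disc of radius $r$ solves \eqref{B} precisely when
$\lambda r\log(1/r)=1$. This equation has no root for $\lambda<e$, one for $\lambda=e$,
and two for $\lambda>e$. The large solution is called elliptic, and the small one, which
is unstable, hyperbolic. Flucher and Rumpf \cite{FR} conjectured that the same picture
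holds in every convex domain; see also the discussions in \cite{CT,HO}.

Several parts of this picture are known. Convex solutions in the plane were studied by
Acker \cite{Ac}. Henrot and Shahgholian \cite{HS} proved that convex solutions exist
exactly when $\lambda$ is at least a constant $\Lambda(\Omega)$. Cardaliaguet and Tahraoui
\cite{CT} constructed the elliptic family and proved uniqueness of the convex solution at
$\lambda=\Lambda(\Omega)$; see also \cite{BS}. Henrot and Onodera \cite{HO} developed a
perturbation theory for hyperbolic solutions. To our knowledge, no bound on the number of
solutions was available for a general convex domain and $\lambda>\Lambda(\Omega)$. The
obstacle is the presence of unstable solutions, which are seen neither by comparison
arguments nor by a convex relaxation of \eqref{AC}.

Our main result, Theorem \ref{t:main}, is that \emph{in every bounded convex planar domain
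the number of solutions is $0$, $1$ or $2$, exactly as conjectured}. Moreover, the
solutions form a single curve parametrized by their area, and each of them is the unique
set of least capacity with that area.

The proof is based on a duality principle which applies to all critical points (Theorem
\ref{t:dual}). The Legendre transform of a solution solves an obstacle problem on the unit
disc $D$. The obstacle is the support function of $\Omega$ minus $1/\lambda$, and the
energy is
\[
Q(L)=\int_D|\nabla L|^2-\int_{\partial D}L^2 .
\]
This form does not depend on $\Omega$, and it is non-negative on a hyperplane. Thus all
the non-convexity of \eqref{AC} is confined to one direction, and an argument in the spirit
of Ambrosetti and Prodi \cite{AP} counts the solutions. Obstacle problems in the hodograph
plane go back to Brezis and Stampacchia \cite{BrS}. The theorem of Meeks and White
\cite{MW}, on minimal annuli spanning two convex curves, is a geometric counterpart of our
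count.

Before taking the Legendre transform we must exclude disconnected solutions (Theorem
\ref{t:conn}). For this we use Traizet's correspondence between one-phase solutions and
minimal surfaces \cite{Tr}, together with the L\'opez--Ros deformation \cite{LR}, following
the strategy of Ros \cite{Ro}. The argument is given in full in Section \ref{s:conn}.

Our second result, Theorem \ref{t:min}, concerns global minimizers in any dimension. On a
convex domain, \eqref{AC} has at most one non-constant minimizer, and its zero set is
convex. In particular the expectation of \cite{BF} is correct for all convex domains. The
proof, in Section \ref{s:min}, slides Minkowski combinations of level sets, a tool used for
convex solutions in \cite{BS,CT,LS}.

Two questions remain open. We do not count the unstable solutions in dimension $N\ge3$,
where the Legendre transform no longer linearizes the equation. In the plane we show that
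the small solutions decrease in area and in capacity as $\lambda$ grows, but we do not show
that they decrease by inclusion, as they do in the disc.

\section{Setting of the primal problem}\label{s:setting}

\noindent{\bf Standing assumption.} The set $\Omega\subset\R^N$, $N\ge2$, is open,
bounded, convex and non-empty. No smoothness or strict convexity is required. Except in
Theorem \ref{t:min} and Section \ref{s:min}, we take $N=2$.

\begin{definition}\label{d:sol}
A \emph{solution with parameter} $\lambda>0$ is a non-empty compact set $K\subset\Omega$,
which is the closure of an open set of class $C^2$, and for which some
$u\in C(\overline\Omega)$ satisfies \eqref{B}.
\end{definition}

The set $\Omega\setminus K$ is connected, since $u$ would vanish on a component not
reaching $\partial\Omega$. Hence a planar solution is a finite union of disjoint closed
Jordan domains. Their boundaries are analytic, and $u$ extends harmonically across them.
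Writing $P(K)$ for the perimeter, we have
\begin{equation}\label{cap}
\capa(K):=\int_\Omega|\nabla u|^2=\lambda P(K).
\end{equation}
For $0<a<|\Omega|$ we set
\begin{equation}\label{Ca}
\C(a):=\min\Big\{\int_\Omega|\nabla u|^2\ :\ u\in1+H^1_0(\Omega),\ |\{u\le0\}|\ge a\Big\}.
\end{equation}
The minimum exists by the direct method. The Sobolev inequality, applied to $1-u$, gives
\begin{equation}\label{sob}
\C(a)\ge c_\Omega\,a^{\beta}\qquad\text{for some }\beta<1,\text{ with }\beta=1/4\text{ if }N=2 .
\end{equation}

\begin{theorem}[all critical points in the plane]\label{t:main}
Let $N=2$. There is $\Lambda>0$ such that \eqref{B} has no solution for $\lambda<\Lambda$,
exactly one for $\lambda=\Lambda$, and exactly two for $\lambda>\Lambda$. In the last case
one solution is contained in the interior of the other. Moreover:
\begin{itemize}
\item[(i)] every solution is convex, and its boundary has positive curvature;
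\item[(ii)] for each $a\in(0,|\Omega|)$ there is exactly one solution $K_a$ of area $a$,
among all values of the parameter, and its potential is the unique minimizer in \eqref{Ca};
\item[(iii)] the parameter $\lambda(a)$ of $K_a$ is continuous and tends to $+\infty$ at
both ends of $(0,|\Omega|)$. For some $a_0$ it is strictly decreasing on $(0,a_0]$ and
strictly increasing on $[a_0,|\Omega|)$;
\item[(iv)] $\C'(a)=\lambda(a)^2$.
\end{itemize}
\end{theorem}

\begin{theorem}[all global minimizers]\label{t:min}
Let $N\ge2$ and $\lambda_*^2:=\inf_a\C(a)/a>0$. For $\lambda<\lambda_*$ the only minimizer
in \eqref{AC} is $u\equiv1$. For $\lambda=\lambda_*$ there are exactly two minimizers, one
of which is $u\equiv1$. For $\lambda>\lambda_*$ there is exactly one minimizer, and it is
not constant. The non-constant minimizer has a convex zero set.
\end{theorem}

\begin{remark}\label{r:maxwell}
In the plane, let $a^-<a^+$ be the areas of the two solutions for some $\lambda>\Lambda$.
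The least value of $E_\lambda(u)-E_\lambda(1)$ among competitors with $|\{u\le0\}|=a$ is
\[
\C(a)-\lambda^2a=\int_0^a\big(\lambda(s)^2-\lambda^2\big)\,ds .
\]
This function increases up to $a^-$, decreases up to $a^+$, and increases afterwards. Hence
$\lambda_*>\Lambda$, the non-constant minimizer is the large solution, and $\lambda_*$ is
given by the equal area rule $\int_0^{a^+}(\lambda(s)^2-\lambda_*^2)\,ds=0$. The small
solution is never a global minimizer. This applies in particular to the square considered
in \cite{BF}.
\end{remark}

\section{The duality principle}\label{s:dual}

In this section $K$ is a planar solution with parameter $\lambda$. We identify $\R^2$ with
$\mathbb C$ and set
\[
\tau:=1/\lambda,\qquad U:=\tau u,\qquad A:=\Omega\setminus K,\qquad P:=P(K),\qquad
g:=U_{x_1}-iU_{x_2}.
\]
Thus $0<U<\tau$ in $A$, the function $g$ is holomorphic in $A$, and $|g|=1$ on
$\partial K$. We write $h_X$ for the support function of a bounded set $X$.

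\subsection{The underlying idea}
Suppose that $p=\nabla U(x)$ can be used as a coordinate. Then $L(p)=x\cdot p-U(x)$ has
gradient $x$, and is harmonic because $x$ is an anti-holomorphic function of $p$. The free
boundary is sent to the fixed circle $|p|=1$, where $U=0$ becomes the linear condition
$\partial_rL=L$. The fixed boundary $\partial\Omega$ is sent to an unknown curve, along
which $L$ touches $h_\Omega-\tau$. We now justify this exchange of the two boundaries.

\subsection{The shape of solutions}
We first describe $U$ near $\partial\Omega$. Let $U^*$ be a harmonic conjugate of $U$; its
period around $K$ is $P$.

\begin{lemma}[level lines near the fixed boundary]\label{l:collar}
The function $g$ is bounded. For some $c_0<\tau$, the map $U+iU^*$ is conformal from
$\{c_0<U<\tau\}$ onto $(c_0,\tau)\times\R/P\Z$. If $z=z(c+is)$ is its inverse and
$\theta:=\arg z'$ is the angle of $\nabla U$, then $\theta(c,s+P)=\theta(c,s)+2\pi$ and
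\begin{equation}\label{almost}
\theta_s\ge-C(\tau-c)\qquad\text{for $c$ close to $\tau$}.
\end{equation}
\end{lemma}

\begin{proof}
Comparison with affine functions vanishing on supporting lines of $\Omega$ gives
$\tau-U\le C\dist(\cdot,\partial\Omega)$. The interior gradient estimate then bounds $g$.

Let $\phi:D\to\Omega$ be a Riemann map. The function $U\circ\phi$ extends harmonically
across $\partial D$, with non-zero gradient there by the Hopf lemma. This gives the
conformal coordinates, and $z=\phi\circ\psi$ with $\psi$ holomorphic across $\{c=\tau\}$
and $\psi'/\psi>0$ on that line. Since $\Omega$ is convex, $\arg\phi'$ is bounded, and the
boundary values of $\arg(\omega\phi'(\omega))$ are non-decreasing along $\partial D$.
Consequently, for $\sigma>0$ and a fixed $c_1\in(c_0,\tau)$, the function
$\theta(c,s+\sigma)-\theta(c,s)$ is bounded and harmonic in $\{c_1<c<\tau\}$. It has
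non-negative boundary values almost everywhere on $\{c=\tau\}$, and is at least $-C\sigma$
on $\{c=c_1\}$. So it is at least $-C'\sigma(\tau-c)$, and \eqref{almost} follows.
\end{proof}

The proof of the next result uses only Lemma \ref{l:collar}, and is postponed to Section
\ref{s:conn}.

\begin{theorem}[connectedness]\label{t:conn}
Every planar solution is connected.
\end{theorem}

Once $K$ is connected, its convexity follows from a classical hodograph argument.

\begin{proposition}[convexity]\label{p:convex}
For $0\le c<\tau$ the set $\{U\le c\}$ is convex, with positively curved boundary, and
$|\nabla U|\le1$. Let $h(\cdot,c)$ be the support function of this set, and let
$h(\cdot,\tau):=h_\Omega$. Then, for $p\ne0$, the function $h(p,\cdot)$ is continuous and
strictly convex on $[0,\tau]$.
\end{proposition}

\begin{proof}
As $A$ is doubly connected, the coordinates of Lemma \ref{l:collar} extend to all of $A$.
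Write $z'=1/g=e^{\rho+i\theta}$. Since $\rho=0$ on $\{c=0\}$, the function $\theta$ extends
evenly to $|c|<\tau$. The periodic harmonic function $\theta_s$ has mean $2\pi/P$. By
\eqref{almost} and the maximum principle,
\begin{equation}\label{thetas}
\rho_c=\theta_s>0\qquad\text{for }|c|<\tau .
\end{equation}
Hence the level lines are positively curved, and $|\nabla U|=e^{-\rho}\le1$.

Let $x(\theta,c)$ be the point of $\{U=c\}$ with outer normal $e^{i\theta}$. Then
$\partial_ch(e^{i\theta},c)=1/|\nabla U(x(\theta,c))|=e^\rho$. By the Cauchy--Riemann
equations, the derivative of $\rho$ in $c$ at fixed $\theta$ is
$(\theta_s^2+\theta_c^2)/\theta_s>0$. This gives strict convexity. Continuity at $c=\tau$
holds because the sets $\{U\le c\}$ exhaust $\Omega$.
\end{proof}

\subsection{The dual problem}
For $\varphi,\psi\in H^1(D)$ set
\[
Q(\varphi,\psi):=\int_D\nabla\varphi\cdot\nabla\psi-\int_{\partial D}\varphi\psi,\qquad
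Q(\varphi):=Q(\varphi,\varphi).
\]
If $\varphi_k$ are the Fourier coefficients of the trace of $\varphi$, the Dirichlet
principle gives $Q(\varphi)\ge2\pi\sum_k(|k|-1)|\varphi_k|^2$, with equality only for
harmonic $\varphi$. Therefore
\begin{equation}\label{steklov}
\int_{\partial D}\varphi=0\quad\Longrightarrow\quad Q(\varphi)\ge0,\ \text{ with equality
only if $\varphi$ is linear.}
\end{equation}

We associate with the solution $K$ the function
\begin{equation}\label{L}
L(p):=\min_{0\le c\le\tau}\big[h(p,c)-c\big],\qquad p\in\overline D .
\end{equation}
By Proposition \ref{p:convex} the minimum is attained at a single level $\ell(p)$, which is
therefore continuous in $p$. Note that $\ell(0)=\tau$. We put
$G:=\{\ell=\tau\}=\{L=h_\Omega-\tau\}$.

\begin{theorem}[duality principle]\label{t:dual}
The function $L$ is Lipschitz, the set $G$ is compact in $D$, and the following hold.
\begin{itemize}
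\item[(i)] $L\le h_\Omega-\tau$ in $D$, and $L=\partial_rL=h_K$ on $\partial D$.
\item[(ii)] $\mu:=\Delta L$ is a non-negative measure on $G$ of mass $P$, and
\begin{equation}\label{EL}
Q(L,\varphi)=-\int\varphi\,d\mu\qquad\text{for every Lipschitz }\varphi .
\end{equation}
\item[(iii)] $p\cdot\nabla L-L=\ell$. The function $\ell$ is harmonic in $D\setminus G$ and
vanishes on $\partial D$. Moreover $L(p)=h_\Omega(p)-\tau+o(|p|)$ as $p\to0$.
\item[(iv)] $\int h_\Omega\,d\mu=|K|$. Consequently the primal and dual energies agree:
\begin{equation}\label{nogap}
Q(L)=\tau P-|K|=\lambda^{-2}\big(E_\lambda(u)-E_\lambda(1)\big).
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
The functions in \eqref{L} are uniformly Lipschitz in $p$, so $L$ is Lipschitz. For
$p=re^{i\theta}$ their derivative in $c$ is $r/|\nabla U(x(\theta,c))|-1$, which equals
$r-1$ at $c=0$. Hence $\ell=0$ exactly on $\partial D$. If $p\notin G$, then
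$p=\nabla U(x)$ at the point $x=x(\theta,\ell(p))$, and
\[
\ell(p)=U(x),\qquad L(p)=x\cdot p-U(x).
\]
By \eqref{thetas}, $\nabla U$ is a local anti-holomorphic diffeomorphism, also across
$\partial K$. So $x$ is anti-holomorphic in $p$, and $\nabla L=x$. It follows that $L$ and
$\ell$ are harmonic off $G$, and extend harmonically across $\partial D$. This also proves
(i).

For $b<\tau$, define $L^b$ by restricting \eqref{L} to $c\le b$. Inside the smooth curve
$r=|\nabla U(x(\theta,b))|$ this function equals the convex function $h(\cdot,b)-b$.
Outside, it equals $L$ and is harmonic. On the curve the two gradients both equal
$x(\theta,b)$. Thus $L^b$ is subharmonic, and so is its uniform limit $L$. The mass of $\mu$
is $\int_{\partial D}\partial_rL=\int_{\partial D}h_K=P$, and \eqref{EL} is Green's formula.

Since the minimizer in \eqref{L} is unique and continuous, we have
\[
\frac d{d\sigma}L(\sigma p)=h(p,\ell(\sigma p)).
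\]
Taking $\sigma=1$ gives $p\cdot\nabla L=L+\ell$. Integrating over $0<\sigma<1$, and using
$\ell(0)=\tau$, gives the expansion in (iii).

In particular $p\cdot\nabla L$ has a continuous representative, equal to $h_\Omega$ on $G$.
Let $L_\e$ be a mollification of $L$. As $L$ is Lipschitz, $p\cdot\nabla L_\e$ differs by
$O(\e)$ from the mollification of $p\cdot\nabla L$, so it converges uniformly. We can
therefore pass to the limit in Rellich's identity
\[
\int_D(p\cdot\nabla L_\e)\,\Delta L_\e=\frac12\int_{\partial D}
\big((\partial_rL_\e)^2-(\partial_\theta L_\e)^2\big).
\]
This gives $\int h_\Omega\,d\mu=\frac12\int_{\partial D}(h_K^2-(\partial_\theta h_K)^2)=|K|$.
Finally $Q(L)=-\int(h_\Omega-\tau)\,d\mu$ by \eqref{EL}, and \eqref{nogap} follows from
\eqref{cap}.
\end{proof}

\begin{remark}
Statements (i) and (ii) say that $L$ is a critical point of $Q$ on the convex set
$\{L\le h_\Omega-\tau\}$. The contact set $G$ may have empty interior: for a polygon it is a
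union of radial segments. No regularity of $G$ is used below.
\end{remark}

\section{Counting the solutions}\label{s:count}

\subsection{Two comparison results}
The objects associated with a solution $K_i$ carry the same index. We shall repeatedly use
the following consequence of \eqref{steklov}:
\begin{equation}\label{rigid}
\int_{\partial D}\varphi=0,\quad Q(\varphi)\le0,\quad\varphi(p)=o(|p|)\text{ at }0
\qquad\Longrightarrow\qquad\varphi\equiv0 .
\end{equation}
By Theorem \ref{t:dual}(iii), the last hypothesis holds for $L_0-L_1$ whenever
$\lambda_0=\lambda_1$.

\begin{proposition}[at most two solutions]\label{p:two}
For each $\lambda$ there are at most two solutions. If there are two, one is contained in
the interior of the other.
\end{proposition}

\begin{proof}
\emph{Step 1 (ordering).} Let $K_0\ne K_1$ have the same parameter, and set $w=L_1-L_0$.
Since the obstacle is the same, $w\le0$ on $G_0$ and $w\ge0$ on $G_1$. By \eqref{EL},
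\[
Q(w^+)=Q(w,w^+)=-\int w^+d\mu_1\le0,\qquad Q(w^-)=-Q(w,w^-)=-\int w^-d\mu_0\le0 .
\]
Also $Q(w^+,w^-)=0$, so $Q\le0$ on the span of $w^+$ and $w^-$. If both were non-zero, this
span would contain a non-zero function with zero mean on $\partial D$, contradicting
\eqref{rigid}. Hence $w$ has a sign, say $w\ge0$.

Near $\partial D$ the function $w$ is harmonic, and $\partial_rw=w=h_{K_1}-h_{K_0}\not\equiv0$
on $\partial D$. By the Hopf lemma, $w>0$ on $\partial D$. Thus $K_0$ lies in the interior
of $K_1$.

\smallskip
\emph{Step 2 (no third solution).} Suppose there are three solutions. By Step 1 we may
assume $L_0\le L_1\le L_2$, and then $G_0\subset G_1\subset G_2$. The functions
$w_1=L_1-L_0$ and $w_2=L_2-L_1$ are positive on $\partial D$, and $Q(w_i)\le0$ by Step 1.
Since $w_2=0$ on $G_1$,
\[
Q(w_1,w_2)=-\int w_2\,d(\mu_1-\mu_0)=0 .
\]
Choose $\alpha>0$ so that $w_1-\alpha w_2$ has zero mean on $\partial D$. By \eqref{rigid},
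$w_1=\alpha w_2$. So $w_1$ vanishes on $G_1$, which means that $G_0=G_1$.

The continuous functions $\ell_0$ and $\ell_1$ are then harmonic in the same open set, and
have the same boundary values. Hence they coincide, and $p\cdot\nabla w_1=w_1$ by Theorem
\ref{t:dual}(iii). So $w_1$ is homogeneous of degree one. As $w_1(p)=o(|p|)$, it vanishes
identically, a contradiction.
\end{proof}

\begin{proposition}[the area determines the solution]\label{p:area}
Two solutions with the same area coincide, whatever their parameters.
\end{proposition}

\begin{proof}
Let $|K_0|=|K_1|=a$, and label the solutions so that $\tau_0/P_0\le\tau_1/P_1$. By Theorem
\ref{t:dual},
\[
Q(L_0,L_1)=-\int L_1\,d\mu_0\ge-\int(h_\Omega-\tau_1)\,d\mu_0=\tau_1P_0-a .
\]
The function $\varphi=L_0/P_0-L_1/P_1$ has zero mean on $\partial D$. Using \eqref{steklov}
and \eqref{nogap}, we get
\[
0\le Q(\varphi)\le\frac{\tau_0P_0-a}{P_0^2}+\frac{\tau_1P_1-a}{P_1^2}
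-2\,\frac{\tau_1P_0-a}{P_0P_1}
=\frac{\tau_0}{P_0}-\frac{\tau_1}{P_1}-a\Big(\frac1{P_0}-\frac1{P_1}\Big)^2\le0 .
\]
Thus $P_0=P_1$, $\tau_0=\tau_1$ and $Q(\varphi)=0$. By \eqref{rigid} we have $L_0=L_1$, and
so $K_0=K_1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Statement (i) is contained in Proposition \ref{p:convex}.

Let $d:=\dist(\cdot,\partial\Omega)$. For $v\in H^1_0(\Omega)$ with $0\le v\le1$, and for
$M>0$, put $\zeta=(v-Md)^+$. Since $d$ is concave, $\int\nabla d\cdot\nabla\zeta\ge0$. Hence,
in any dimension,
\begin{equation}\label{cut}
\int_\Omega|\nabla v|^2-\int_\Omega|\nabla\min(v,Md)|^2\ \ge\ \int_\Omega|\nabla\zeta|^2
\ \ge\ M^2\,\big|\{v=1\}\cap\{d<1/M\}\big| .
\end{equation}

\emph{Step 1 (proof of (ii)).} Let $u$ be a minimizer in \eqref{Ca}. Then $0\le u\le1$ by
truncation. Also $K=\{u=0\}$ has area exactly $a$, since otherwise $u$ would be harmonic in
every small ball.

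Fix a smooth vector field $X$, compactly supported in $\Omega$, with
$\int_K\operatorname{div}X>0$. Its flow increases the area of the zero set by any small
amount $m$, at an energy cost at most $C_0m$. Apply \eqref{cut} to $v=1-u$, with $M$ so large
that $M^2>C_0$, the layer $\{d<1/M\}$ is small, and this layer misses the support of $X$.
The truncation loses the area $m=|K\cap\{d<1/M\}|$ and saves at least $M^2m$. Restoring the
area with the flow, we see that $m=0$. So $u$ is harmonic and positive near $\partial\Omega$.

We now apply, on a smooth subdomain containing $K$, the regularity theorem for
volume-constrained minimizers (\cite{AAC}, which relies on \cite{AC}; see also \cite{V}). In
the plane it states that $u$ is locally Lipschitz and harmonic in $\{u>0\}$, that the free
boundary is an analytic curve separating $\{u>0\}$ from the interior of $\{u=0\}$, and that
$|\nabla u|$ is a positive constant on it. Hence $K$ is a solution. Proposition \ref{p:area}
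now gives (ii).

\smallskip
\emph{Step 2 (continuity, and proof of (iv)).} Deforming $K_a$ by a flow and using
Hadamard's formula, we find
\begin{equation}\label{had}
\C(a')\le\C(a)+\lambda(a)^2(a'-a)+o(|a'-a|)\qquad\text{as }a'\to a .
\end{equation}
Let $a_j\to a$. A weak limit of the corresponding minimizers is admissible for $\C(a)$. By
\eqref{had} it is the minimizer, and $\C(a_j)\to\C(a)$. Any Hausdorff limit of the convex
sets $K_{a_j}$ has area $a$ and is contained in $K_a$, so it equals $K_a$. The perimeter is
continuous on convex sets, and therefore $\lambda(a)=\C(a)/P(K_a)$ is continuous. Together
with \eqref{had}, this gives (iv).

\smallskip
\emph{Step 3 (the two ends).} Since $|\nabla U|\le1$, we have $K_a\subset\{d\ge1/\lambda(a)\}$.
Hence $\lambda(a)\to+\infty$ as $a\to|\Omega|$.

Suppose that $\lambda(a)$ stays bounded along a sequence $a\to0$. Then
$P/\tau\le\lambda P(\Omega)$ is bounded. The function $\theta_s$ in \eqref{thetas} is positive
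and harmonic for $|c|<\tau$, is $P$-periodic, and has mean $2\pi/P$. By Harnack's inequality,
$\theta_s\le C/P$ on $\{c=0\}$, where $\theta_s$ is the curvature of $\partial K_a$. So $K_a$
contains a disc of radius $P/C$, and $P\le C'\sqrt a$. By \eqref{cap} and \eqref{sob},
$\lambda(a)\ge c\,a^{-1/4}$, a contradiction.

\smallskip
\emph{Step 4 (conclusion).} The continuous function $\lambda(\cdot)$ tends to $+\infty$ at
both ends, and takes each value at most twice by Proposition \ref{p:two}. Let
$\Lambda=\lambda(a_0)$ be its minimum. Each value larger than $\Lambda$ is taken on both sides
of $a_0$, hence exactly once on each side. If $\Lambda$ were taken at a second point, a value
taken between the two minimum points would be taken at least three times. So
$\lambda(\cdot)$ is injective on each side of $a_0$, which proves (iii). The count follows
from (ii) and (iii), and the inclusion from Proposition \ref{p:two}. \qed

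\section{Global minimizers in any dimension}\label{s:min}

In this section $N\ge2$. We work with $v=1-u\in H^1_0(\Omega)$, extended by zero. For a
measurable weight $q$ lying between two positive constants, set
\[
J_q(v):=\int_\Omega|\nabla v|^2-\int_{\{v\ge1\}}q^2,\qquad K_v:=\{v\ge1\}.
\]
Thus $J_\lambda(v)=E_\lambda(1-v)-E_\lambda(1)$. We use the following standard properties of
a minimizer $v$ of $J_q$; see \cite{AC,V}.
\begin{itemize}
\item[(a)] $0\le v\le1$. The function $v$ is locally Lipschitz and superharmonic in $\Omega$,
and harmonic in $\Omega\setminus K_v$. The set $K_v$ has positive lower density at each of
its points.
\item[(b)] Let $x\in\Omega\cap\partial K_v$, and let $q$ be constant near $x$. Then
$\limsup_{y\to x}|\nabla v(y)|\le q$. If $x$ lies on the boundary of a ball contained in $K_v$
or in its complement, then $1-v(y)=q\,((y-x)\cdot\nu)^++o(|y-x|)$, where $\nu$ is the
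corresponding normal.
\end{itemize}

\begin{lemma}[gradient bound]\label{l:lip}
If $v\ne0$ minimizes $J_\lambda$, then $v$ is $\lambda$-Lipschitz on $\R^N$, the set $K_v$ is
non-empty and compact in $\Omega$, and $\Omega\setminus K_v$ is connected.
\end{lemma}

\begin{proof}
For $M>\lambda$, minimality and \eqref{cut} give $\zeta=0$. Hence $v\le\lambda d$, and the
statements on $K_v$ follow from (a) and the maximum principle. Fix $\e>0$. For small
$|\xi|$, the function $v(x+\xi)-v(x)$ is subharmonic on $\{x\in\Omega:x+\xi\notin K_v\}$. On
the boundary of this set it is at most $(\lambda+\e)|\xi|$, by the bound $v\le\lambda d$ and by
(b). So $|\nabla v|\le\lambda+\e$.
\end{proof}

Let $v_0,v_1$ be non-zero minimizers of $J_\lambda$, possibly equal. For $0<t<1$ set
\[
v_t(x):=\max\big\{\min(v_0(x_0),v_1(x_1))\ :\ (1-t)x_0+tx_1=x\big\}.
\]
The superlevel sets of $v_t$ are the Minkowski combinations of those of $v_0$ and $v_1$. In
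particular $K_t:=K_{v_t}=(1-t)K_{v_0}+tK_{v_1}$. The function $v_t$ is $\lambda$-Lipschitz,
and vanishes outside $\Omega$ because $\Omega$ is convex. The next lemma is well known for
convex level sets \cite{LS}; we need it without that hypothesis.

\begin{lemma}[Minkowski combinations]\label{l:mink}
The function $v_t$ is subharmonic in $\R^N\setminus K_t$.
\end{lemma}

\begin{proof}
Let $\varphi\in C^2$ touch $v_t$ from above at $x$, with $c=v_t(x)<1$. We must show that
$\Delta\varphi(x)\ge0$, which is clear if $c=0$. Let $c>0$ and let $(x_0,x_1)$ be optimal. Then
$v_0(x_0)=v_1(x_1)=c$, since otherwise one of the functions $v_i$ would have a local maximum in
$\Omega\setminus K_{v_i}$. For all $y_0,y_1$ with $(1-t)y_0+ty_1$ near $x$,
\begin{equation}\label{touch}
\varphi((1-t)y_0+ty_1)\ge\min(v_0(y_0),v_1(y_1)).
\end{equation}
Put $\eta=\nabla\varphi(x)$, $p_i=\nabla v_i(x_i)$ and $A_i=D^2v_i(x_i)$. At first order,
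\eqref{touch} gives $(1-t)\eta=\alpha p_0$ and $t\eta=(1-\alpha)p_1$ for some $\alpha\in[0,1]$.

If $p_0=0$, then $\eta=0$. Taking $y_1=x_1$, we see that $D^2\varphi(x)[\xi,\xi]\ge0$ whenever
$A_0[\xi,\xi]=0$. A traceless quadratic form vanishes on the vectors of some orthonormal
basis, so $\Delta\varphi(x)\ge0$. The case $p_1=0$ is symmetric.

Otherwise $\eta\ne0$ and $\eta=r_ip_i$, with $r_i>0$ and $(1-t)r_0+tr_1=1$. Choose
\[
y_i=x_i+r_i\xi-\tfrac12r_i^3A_i[\xi,\xi]\,\eta/|\eta|^2 .
\]
Then $v_i(y_i)=c+\eta\cdot\xi+o(|\xi|^2)$, and \eqref{touch} gives
$D^2\varphi(x)\ge(1-t)r_0^3A_0+tr_1^3A_1$. The right-hand side has zero trace.
\end{proof}

\begin{proposition}[sliding]\label{p:slide}
For each $T\in[0,1]$ there is a minimizer $V$ of $J_\lambda$ such that
$K_V=Z:=\bigcup_{0\le t\le T}K_t$.
\end{proposition}

\begin{proof}
Assume $B_r\subset\Omega$. For small $\e>0$ put $s=1+\e/r$, so that
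$(\Omega+\overline B_\e)/s\subset\Omega$. Define
\[
v_t^\e(x):=\max_{|\xi|\le\e}v_t(sx+\xi),\qquad K^\e_t:=(K_t+\overline B_\e)/s .
\]
The function $v^\e_t$ is $s\lambda$-Lipschitz, vanishes outside $\Omega$, equals $1$ on $K_t^\e$,
and is subharmonic off $K_t^\e$. Let $O$ be the open $\e$-neighbourhood of
$\bigcup_{t\le T}K_t^\e$. Let $w$ minimize $J_q$, where $q=s^2\lambda$ in $O$ and $q=\e$ elsewhere.

We claim that $K_0^\e\subset K_w$. For $|\xi|\le\e$, the function $\tilde v=v_0(s\,\cdot+\xi)$
minimizes $J_{s\lambda}$ on the domain $(\Omega-\xi)/s$. Since
$J_q(\max(w,\tilde v))+J_q(\min(w,\tilde v))=J_q(w)+J_q(\tilde v)$, we have
$J_q(\min(w,\tilde v))\le J_q(\tilde v)$. As $K_{\tilde v}\subset O$, this reads
\[
J_{s\lambda}(\min(w,\tilde v))+(s^4-s^2)\lambda^2\,|K_{\tilde v}\setminus K_w|\le
J_{s\lambda}(\tilde v).
\]
So $|K_{\tilde v}\setminus K_w|=0$, and the claim follows from (a).

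Suppose now that $K_t^\e\subset K_w$ for some $t\le T$. Then $w\ge v_t^\e$ by the maximum
principle. A point $x\in K_t^\e\cap\partial K_w$ would lie on a ball contained in $K_w$, and
would satisfy $1-w(y)\le s\lambda|y-x|$. This contradicts (b), since $q=s^2\lambda$ near $x$. So
$K_t^\e$ lies in the interior of $K_w$. By continuity in $t$, we obtain $K_t^\e\subset K_w$ for
all $t\le T$. In particular $w=1$ on $Z/s$. Moreover
\[
\int_\Omega|\nabla w|^2-s^4\lambda^2|O|-\e^2|\Omega|\le J_q(w)\le J_q(\tilde v)\le
s^{2-N}J_\lambda(v_0).
\]

Let $\e\to0$. Since $Z$ is compact, $\limsup|O|\le|Z|$. A weak limit $V$ of the functions $w$
equals $1$ almost everywhere on $Z$, and satisfies
$\int|\nabla V|^2-\lambda^2|Z|\le J_\lambda(v_0)$. So $V$ is a minimizer, and $K_V$ agrees with $Z$
up to a null set. By (a), both sets are compact and have positive density at each of their
points. Hence they coincide.
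\end{proof}

\noindent\emph{Proof of Theorem \ref{t:min}.}

\emph{Step 1 (the threshold).} By \eqref{sob}, $\lambda_*>0$. For $\lambda<\lambda_*$ we have
$J_\lambda(v)>0$ for all $v\ne0$, while $\min J_\lambda<0$ for $\lambda>\lambda_*$. In the second
case a minimizer satisfies $\C(|K_v|)\le\lambda^2|K_v|$. By \eqref{sob}, $|K_v|$ stays away from
zero as $\lambda\downarrow\lambda_*$, and a weak limit is a non-zero minimizer of
$J_{\lambda_*}$. It remains to prove convexity and uniqueness of non-zero minimizers.

\smallskip
\emph{Step 2 (convexity).} Apply Proposition \ref{p:slide} with $v_1=v_0$ and $T=1$. Then $Z$
lies between $K_0$ and its convex hull. Let $x\in K_0$ maximize the first coordinate. By (b),
$V$ and $v_0$ have the same first order expansion at $x$. The function $V-v_0$ is non-negative
and harmonic in the connected set $\Omega\setminus Z$, so it vanishes there by the Hopf lemma.
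Thus $v_0=1$ on $\partial Z$, and hence on $Z$. So $K_0=Z$, which means that $K_0$ is convex.

\smallskip
\emph{Step 3 (uniqueness).} The maximum of two minimizers is a minimizer, so it suffices to
consider non-zero minimizers $v_0\le v_1$. Take $T=1/2$, so that $Z=K_{1/2}$ by Step 2. The
function $V-v_{1/2}$ is non-negative and superharmonic in $\Omega\setminus Z$. By (b) and the
Lipschitz bound on $v_{1/2}$, it is $o(r)$ at distance $r$ from $Z$ along an outer normal. By
the Hopf lemma, $v_{1/2}=V$. So $v_{1/2}$ is harmonic in $\Omega\setminus Z$.

We use two facts on the capacitary potential of a convex ring. Its gradient does not vanish,
and its superlevel sets are convex with positive principal curvatures \cite{Le}. Their support
function $h(\theta,c)$, for $\theta\in S^{N-1}$ and $0<c<1$, satisfies \cite{LS}
\begin{equation}\label{supp}
h_{cc}=h_c^2\operatorname{tr}b^{-1}+b^{-1}\nabla h_c\cdot\nabla h_c,\qquad
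b:=\nabla^2h+hI>0,
\end{equation}
where $\nabla$ is the covariant derivative on the sphere.

Let $h^0,h^1$ correspond to $v_0,v_1$. Then $h^0$, $h^1$ and their average all solve
\eqref{supp}. The function $(\xi,b)\mapsto b^{-1}\xi\cdot\xi$ is convex, and it is affine on a
segment only if $b^{-1}\xi$ is constant along it. Hence $h_cb^{-1}$ and $b^{-1}\nabla h_c$ are the
same for $h^0$ and $h^1$, and so is $\nabla\log|h_c|$. Therefore
\[
h^1_c=\varrho(c)\,h^0_c,\qquad b^1=\varrho(c)\,b^0
\]
for some function $\varrho$. The averages $m_i(c)$ of $h^i$ over the sphere then satisfy
$m_1'=\varrho m_0'$ and $m_1=\varrho m_0$, so $\varrho$ is constant. As $c\to0$ both $h^i$ tend to
$h_\Omega$. This gives $\varrho=1$, and then $h^0=h^1$. \qed

\section{Completion of the proofs}\label{s:conn}

It remains to prove Theorem \ref{t:conn}. We use the notation of Section \ref{s:dual}, and
assume by contradiction that $K$ has components $K^1,\dots,K^n$ with $n\ge2$. We deform the
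graph of $U$ through minimal surfaces, and show that each of them bounds an immersed solid. At
the end of the deformation, this solid provides a connection between two components which
cannot exist.

\smallskip
\emph{Step 1 (a family of minimal surfaces).} Define locally $F:=-\overline{\int g^2\,dz}$.
Along a level line of $U$ the form $g\,dz$ is purely imaginary, and so
\begin{equation}\label{dF}
dF=|g|^2\,dz\qquad\text{along the level lines of }U .
\end{equation}
In particular $dF=dz$ on $\partial K$. Thus $F$ has no periods, and is single valued on
$A\cup\partial K$. Extending it by $z+\text{const}$ in each $K^j$, we obtain a Lipschitz
function on $\Omega$. For $t>0$ set
\[
H_t:=z+tF,\qquad X_t:=(H_t,\,2\sqrt t\,U):A\cup\partial K\to\mathbb C\times\R .
\]
The map $X_t$ is harmonic. It is conformal, because
$\partial_zH_t\,\partial_z\overline{H_t}+(2\sqrt t\,\partial_zU)^2=-tg^2+tg^2=0$, and its
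conformal factor is $1+t|g|^2$. So $X_t$ is a minimal immersion. No open part of it is planar,
since $g$ is not constant. Let $\nu_t$ be the unit normal
$\partial_1X_t\times\partial_2X_t/|\partial_1X_t\times\partial_2X_t|$. Its vertical component has
the sign of the Jacobian of $H_t$, which is $1-t^2|g|^4$.

\smallskip
\emph{Step 2 (the final time).} By Lemma \ref{l:collar}, $g$ has finitely many zeros. The
points at which $F$ takes one of the values $F(\{g=0\})$ form a discrete subset of
$A\cup\partial K$. Choose a path $\gamma$ in $A\cup\partial K$ which avoids them and joins
$\partial K^1$ to $\partial K^2$. Let $c_1:=\max_\gamma U<\tau$.

As $t\to\infty$, $H_t/t$ converges uniformly to $F$, and the sets $\{U\le c_1,\ t|g|^2\le1\}$
shrink to zeros of $g$. We can therefore fix $T>1$ such that, for $y\in A\cup\partial K$,
\begin{equation}\label{down}
U(y)\le c_1,\quad H_T(y)\in H_T(\gamma)\qquad\Longrightarrow\qquad\nu_T(y)\cdot e_3<0 .
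\end{equation}

\smallskip
\emph{Step 3 (the boundary curves stay embedded).} On each $\partial K^j$ the map $H_t$ is a
homothety. Hence, for all $t\le T$, it embeds each of the $n$ components of $\{U=c\}$ when $c$
is small.

We claim that $H_t$ also embeds the curve $\{U=c\}$, for all $t\le T$, when $c$ is close to
$\tau$. By \eqref{almost}, the tangent angle of this curve has total variation at most
$2\pi+2\delta$, where $\delta\to0$ as $c\to\tau$. Its length is therefore at most
$(2\pi+2\delta)\operatorname{diam}\Omega$. By \eqref{dF}, its image under $H_t$ has the same unit
tangent $\mathbf t$, and the speed is multiplied by $1+t|g|^2$, which is bounded.

A double point would split the curve into two arcs with closed images. On each arc the tangent
angle varies by at least $\pi$, hence by at most $\pi+2\delta$. So on each arc there is a unit
vector $e$ with $\mathbf t\cdot e\ge-\delta$. Since the image is closed, we have
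$\int(1+t|g|^2)\,\mathbf t\cdot e=0$ along the arc, and it follows that
$\int|\mathbf t\cdot e|\le C\delta$. Thus $\{U=c\}$ lies in the union of two strips of width
$C\delta$. This is impossible for small $\delta$, because $\{U=c\}$ converges to
$\partial\Omega$. The claim is proved.

\smallskip
\emph{Step 4 (closing the surfaces).} Fix $b\in(c_1,\tau)$ and $\e>0$ such that the conclusions
of Step 3 hold, and $g\ne0$, at all levels in $[0,\e]\cup[b-\e,b]$. Let
$\Sigma:=\{U\le b\}\cap(A\cup\partial K)$. Fix $t_1\in(0,T)$ so small that $H_{t_1}$ is injective
and has positive Jacobian. Then $X_{t_1}(\Sigma)$ is a graph.

Complete this graph to a smoothly embedded sphere, by adding $n$ caps below height $0$ and one
cap on top. We choose caps whose horizontal sections are Jordan curves, cut transversally,
which shrink to a single tip. We also put the $n$ lower tips at the same height. By an
\emph{end} we mean a cap together with the adjacent collar, which is a component of
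$\Sigma\cap\{U\le\e\}$ or the set $\{b-\e\le U\le b\}$.

By Step 3 and the isotopy extension theorem, the motion of each collar for $t\in[t_1,T]$ is
induced by an isotopy of $\R^3$ taking horizontal planes to horizontal planes. We move the
corresponding cap by this isotopy. The result is a smooth family of immersions $Y_t:S\to\R^3$
of a sphere $S\supset\Sigma$, with $Y_t=X_t$ on $\Sigma$. Each $Y_t$ embeds each end, although
different ends may cross. We extend the normal $\nu_t$ continuously to $S$.

A \emph{filling} of $Y_t$ is a compact flat $3$-manifold $M$ with boundary $S$, together with a
local isometry $M\to\R^3$ which extends $Y_t$ and for which $\nu_t$ points inwards. The
embedding $Y_{t_1}$ has a filling, namely the region it encloses. Every filling has the
following property:
\begin{equation}\label{sep}
\text{\emph{the part of $M$ at height at most $2\sqrt t\,\e$ has $n$ components, one for each lower end.}}
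\end{equation}
Indeed, consider a horizontal section of $M$ in this range, above the tips. It is a compact
surface immersed in a plane, so each of its components has a boundary. It is bounded by $n$
curves, each of total curvature $+2\pi$. By the Gauss--Bonnet formula, a component with $k$
boundary curves has Euler characteristic $k$. As this characteristic is at most $2-k$, we get
$k=1$. So the section consists of $n$ discs. The height is a submersion on both $M$ and
$\partial M$ in this range, so these discs form $n$ product families, which close up at the
tips. This proves \eqref{sep}, and shows that the section at height $0$ consists of $n$ discs.

\smallskip
\emph{Step 5 (every $Y_t$ has a filling).} For a filling $M$, let $\iota(M)$ be the supremum of
the numbers $r$ such that the inward normal exponential map embeds $S\times[0,r)$ into $M$. We
claim that $\iota(M)\ge r_0>0$, uniformly over $t\in[t_1,T]$ and over all fillings.

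The principal curvatures of $Y_t$ are uniformly bounded. If $\iota=\iota(M)$ is small, there are
no focal points within distance $2\iota$. Hence two distinct points $x,y\in S$ have normal
segments of length $\iota$ ending at the same point $m$. Near $m$, let $d_x$ and $d_y$ be the
smooth distance functions to the pieces of $S$ around $x$ and $y$. Then
\begin{equation}\label{frankel}
d_x+d_y\ge2\iota\qquad\text{near }m .
\end{equation}
Otherwise, moving a point along the longer of its two normal segments, we would reach a point
where $d_x<\iota$ and $d_y<\iota$, contradicting the definition of $\iota$. So $d_x+d_y$ has a
local minimum at $m$. The two segments therefore form one straight segment, and
$\nu_t(x)=-\nu_t(y)$.

Suppose that both $x$ and $y$ lie in the interior of $\Sigma$. The distance $\sigma$ to a minimal
surface with principal curvatures $\pm\kappa$ satisfies
\[
\Delta\sigma=-\frac{2\kappa^2\sigma}{1-\kappa^2\sigma^2}\le0 .
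\]
By \eqref{frankel} and the strong maximum principle, $d_x+d_y$ is constant near $m$. Then
$\kappa=0$ near $x$, which contradicts Step 1.

Thus one of the two points lies in a closed cap. If $\iota$ is small, the whole segment then lies
either below height $2\sqrt t\,\e$ or above height $2\sqrt t\,(b-\e)$. In both cases $x$ and $y$
belong to the same end; in the first case this follows from \eqref{sep}. The ends form a compact
family of embeddings. So two points of one end with opposite normals have images at a distance
bounded below, and this distance is $2\iota$. The claim is proved.

Now let $Y_t$ have a filling $M$. Enlarge $M$ by an exterior collar, so that $S$ has a two-sided
tubular neighbourhood of uniform width. There is $\eta>0$, independent of $t$ and $M$, such that
for $|t'-t|\le\eta$ the immersion $Y_{t'}$ lifts to a normal graph over $S$ inside this
neighbourhood. The region bounded by that graph is a filling of $Y_{t'}$. Starting from $t_1$, we
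reach $T$ in finitely many steps.

\smallskip
\emph{Step 6 (conclusion).} Let $M$ be a filling of $Y_T$. From each $x\in\gamma$, follow in $M$
the geodesic directed vertically downwards, until it reaches height $0$. By \eqref{down}, this
geodesic starts by entering $M$. It cannot meet $\partial M$ again at a height $\ge0$. Indeed, by
\eqref{down}, the downward direction would point strictly into $M$ at the first such point,
whereas the geodesic arrives there from inside.

The endpoint of the geodesic is therefore well defined, and depends continuously on $x$. It
equals $x$ when $x\in\partial K$. We have obtained a path in the section of $M$ at height $0$
which joins $\partial K^1$ to $\partial K^2$. This contradicts \eqref{sep}, and proves Theorem
\ref{t:conn}. \qed

\end{document}
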